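\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Decay of Schr\"odinger waves]
{On the equivalence of the decay properties of free and perturbed
Schr\"odinger waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q41; Secondary 35B60, 42A38}

\begin{abstract}
We prove that every nonzero solution of a Schr\"odinger equation with a
time-dependent potential dominates a nonzero one-dimensional free wave, on
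all half-spaces $x_1>r$ and at all times, and conversely. The potential has
to vanish at infinity in a weak sense, but it may be large, complex and
scaling critical. For arbitrary rates of decay, unique continuation from two
times is therefore equivalent to an uncertainty principle for the Fourier
transform on half-lines. In particular, we obtain the sharp logarithmic
integral form of the Paley--Wiener theorem for linear and nonlinear
Schr\"odinger evolutions.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{EKPV10}, L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega proved that
Hardy's uncertainty principle survives the addition of a potential. They
considered the equation
\begin{equation}\label{eq}
\p_tu=i(\Delta u+V(x,t)u),\qquad (x,t)\in\rr^n\times[0,T],
\end{equation}
with, for instance, a bounded complex potential satisfying
\begin{equation}\label{tail}
\lim_{R\to\infty}\|V\|_{L^1_tL^\infty(|x|>R)}=0,
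\end{equation}
and showed that $u\equiv0$ as soon as
\begin{equation}\label{hardy}
e^{A|x|^2}u(0),\ e^{B|x|^2}u(T)\in L^2(\rr^n)
\end{equation}
for some $A,B>0$ with $16ABT^2>1$.

When $V=0$, results of this kind are statements about the Fourier transform
$\hat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$. Let us call
$v(t)=e^{it\p_x^2}v_0$, with $v_0\in L^2(\rr)$, a \emph{free wave}. Then
\begin{equation}\label{fourier}
v(x,T)=(2iT)^{-1/2}e^{ix^2/4T}\hat f(x/2T),\qquad f(x):=e^{ix^2/4T}v_0(x).
\end{equation}
There is no such formula for \eqref{eq}, and the classical uncertainty
principles have been carried over one at a time, by Carleman and convexity
estimates. We refer to \cite{KPV03} and \cite{IK} for support conditions, to
\cite{EKPV11} for decay of Morgan type, to \cite{FLY} for variable
coefficients, and to the survey \cite{EKPV12}. To our knowledge, the slowest
decay that has been reached is the one in the following result. (A magnetic
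version was recently given in \cite{SWZZ}.)

\begin{known}\cite{KPV14}
Let $V$ be bounded and satisfy \eqref{tail}, and let
$u\in C([0,T]:L^2(\rr^n))$ solve \eqref{eq}. If $u(0)$ vanishes on a
half-space $\{x_1>r_0\}$ and $e^{\beta|x_1|}u(T)\in L^2(\rr^n)$ for some
$\beta>0$, then $u\equiv0$.
\end{known}

For $V=0$ exponential decay is not needed. By the theorems of Paley and Wiener
\cite{PW} and Ingham \cite{In}, what matters is the divergence of a
logarithmic integral. On the other hand, not every uncertainty principle
persists. If $16ABT^2=1$, then \eqref{hardy} forces $u\equiv0$ when $V=0$, but
there are counterexamples with complex potentials \cite{EKPV10} and, for
$n=1$, with real ones \cite{FS}. So one would like to know exactly which rates
of decay force a solution of \eqref{eq} to vanish.

The complementary problem, that of constructing solutions with a given decay,
was studied by L. Dawson, H. McGahagan and G. Ponce \cite{DMP} for the
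one-dimensional equation
\begin{equation}\label{var}
\p_tu=i(\p_x(a(x,t)\p_xu)+W(x,t)u).
\end{equation}
They obtained solutions with $e^{\beta x}u\in C([0,T]:L^2(\rr))$, for a small
$T$ depending on $\beta$, by prescribing the negative frequencies of the
weighted solution at $t=0$ and its positive frequencies at $t=T$.

Here we shall solve their boundary value problem with a \emph{complex}
parameter, and use it to reduce both problems for \eqref{eq}, with no loss and
for all rates of decay, to the case of free waves.

To describe the potentials, fix $p,q\in[1,\infty]$ with $2/p+n/q=2$ and
$(n,q)\neq(2,1)$, and define on $\rr^n\times[0,T]$ the spaces
\begin{gather*}
Z:=L^1_tL^\infty_x+L^p_tL^q_x,\\
X:=C([0,T]:L^2)\cap L^{2p'}_tL^{2q'}_x,\qquad
Y:=L^1_tL^2_x+L^{(2p')'}_tL^{(2q')'}_x .
\end{gather*}
We denote by $\cV$ the closure in $Z$ of the bounded, compactly supported,
complex functions. It contains every $V\in L^1_tL^\infty_x$ satisfying
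\eqref{tail} and, if $p,q<\infty$, all of the scaling critical space
$L^p_tL^q_x$. The pair $(2p',2q')$ is admissible for the Strichartz estimates
\cite{KT}, and $\|Vu\|_Y\le\|V\|_Z\|u\|_X$. Moreover, if $V\in\cV$, then
$[0,T]$ is a finite union of intervals on which the $Z$-norm of $V$ is small.
Hence \eqref{eq} has a unique solution in $X$ for any $L^2$ data given at any
time. By a solution we always mean one in $X$; for $p=1$ this is just
$C([0,T]:L^2)$. Decay will be measured by the tails
\[
m_u(r,t):=\Big(\int_{x_1>r}|u(x,t)|^2dx\Big)^{1/2}.
\]

\begin{theorem}\label{T1}
Let $n\geq1$, $T>0$ and $V\in\cV$.

{\rm(a)} For every nonzero solution $u$ of \eqref{eq} there is a nonzero free
wave $v$ such that
\[
m_v(r,t)\le m_u(r,t)\qquad\text{for all }r\in\rr,\ t\in[0,T].
\]

{\rm(b)} For every nonzero free wave $v$ there is a nonzero solution $u$ of
\eqref{eq} such that
\[
m_u(r,t)\le m_v(r,t)\qquad\text{for all }r\in\rr,\ t\in[0,T].
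\]

{\rm(c)} The conclusion of {\rm(a)} also holds if $u\in X$ solves
$\p_tu=i(\Delta u+Vu)+F$, where $F\in L^1_tL^2_x$ vanishes for $x_1>r_0$,
provided that $m_u(r_0,t)>0$ for every $t\in[0,T]$.
\end{theorem}

Thus the potential has no influence on how fast solutions can decay in a given
direction. For example, if we take a Gaussian for $v$ in (b), we obtain a
nonzero solution that lies in $C([0,T]:L^2(e^{2\beta x_1}dx))$ for all
$\beta>0$ at once, with no restriction on $n$, on $T$, or on the size of $V$.

For decay in all directions the potential does matter. The next theorem
identifies the uniqueness statements that hold for every potential: they are
those whose Fourier counterparts remain true on half-lines.

\begin{theorem}\label{T2}
Let $n\ge1$, $T>0$, and let $\omega_0,\omega_T:[1,\infty)\to[0,\infty)$ be
arbitrary functions. The following are equivalent, all bounds being understood
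as $r\to\infty$.
\begin{enumerate}
\item[(i)] There is a nonzero $f\in L^2(\rr)$ with
\[
\|f\|_{L^2(r,\infty)}=O(\omega_0(r)),\qquad
\|\hat f\|_{L^2(r/2T,\infty)}=O(\omega_T(r)).
\]
\item[(ii)] For every $V\in\cV$, equation \eqref{eq} has a nonzero solution
with $m_u(r,t)=O(\omega_t(r))$ for $t=0,T$.
\item[(iii)] The same holds for some $V\in\cV$.
\item[(iv)] For some real, smooth, radial potential, equal to
$(n-1)(n-3)/(4|x|^2)$ when $|x|\ge1$, equation \eqref{eq} has a nonzero smooth
solution with $\|u(t)\|_{L^2(|x|>r)}=O(\omega_t(r))$ for $t=0,T$.
\end{enumerate}
\end{theorem}

We single out three cases in which the answer is explicit.

\begin{theorem}\label{T3}
Let $V\in\cV$. A solution $u$ of \eqref{eq} vanishes identically if it
satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $u(0)$ vanishes on a half-space $\{x_1>r_0\}$, and
\[
\int_1^\infty\frac{\log m_u(r,T)}{r^2}\,dr=-\infty;
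\]
\item[(b)] $e^{\beta x_1}u(0)\in L^2(\rr^n)$ for some $\beta>0$, and
\[
\int_1^\infty e^{-\pi r/(2\beta T)}\log m_u(r,T)\,dr=-\infty;
\]
\item[(c)] $m_u(r,0)=O(e^{-Ar^2})$ and $m_u(r,T)=O(e^{-Br^2})$ as
$r\to\infty$, where $A,B>0$ and $16ABT^2>1$.
\end{enumerate}
These conditions are sharp for each $V\in\cV$. Namely, let $\omega>0$ be
nonincreasing, and suppose that the integral in {\rm(a)} or {\rm(b)} converges
with $\omega$ in place of $m_u(\cdot,T)$. Then some nonzero solution satisfies
the corresponding hypothesis at $t=0$ and has $m_u(r,T)\le\omega(r)$ for
$r\geq1$. Also, {\rm(c)} is not sufficient if $16ABT^2=1$.
\end{theorem}

Parts (a) and (b) each weaken one of the two hypotheses of \cite{KPV14} as far
as possible. Exponential decay may be replaced by the rate $e^{-r/\log r}$, or
vanishing on a half-space by the rate $\exp(-e^{\pi r/(2\beta T)})$. Part (c)
extends the result of \cite{EKPV10} quoted above to unbounded potentials and to
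decay in a single direction. We shall also see that Theorem \ref{T2} gives, in
every dimension, a real potential for which \eqref{hardy} with $16ABT^2=1$ does
not imply $u\equiv0$. This was asked in \cite{EKPV12}, and was shown for $n=1$
in \cite{FS}.

Theorem \ref{T1}(a), and with it the uniqueness part of Theorem \ref{T3},
applies to the difference of two solutions $u_1,u_2\in X$ of
\[
\p_tu=i(\Delta u+\mathcal N(u)),\qquad
|\mathcal N(z)-\mathcal N(z')|\le c\,(|z|+|z'|)^\alpha|z-z'|,\quad\alpha>0,
\]
whenever $|u_j|^\alpha\in\cV$. One takes
$V=(\mathcal N(u_1)-\mathcal N(u_2))/(u_1-u_2)$ where $u_1\ne u_2$, and $V=0$
elsewhere. This covers all solutions in $C([0,T]:H^s)$, $s>n/2$, and also the
$L^2$-solutions in $L^{2(n+2)/n}_{t,x}$ when $\alpha=4/n$.

Theorem \ref{T1}(c) allows us to cut off a solution and disregard the equation
far to the left. In this way we obtain a result for \eqref{var}.

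\begin{corollary}\label{C}
Let $a\in C^\infty(\rr\times[0,T])$ be positive and bounded, and assume that
for some $\epsilon>0$
\[
|\p_t^j\p_x^k(a-1)|\le c\,x^{-2-\epsilon},\qquad x\ge1,\quad j+k\le2.
\]
Let $W\in L^1_tL^\infty_x$ with $\|W\|_{L^1_tL^\infty(x>R)}\to0$ as
$R\to\infty$. If $u\in C([0,T]:H^1(\rr))$ solves \eqref{var} and satisfies one
of the conditions {\rm(a)--(c)} of Theorem \ref{T3}, then $u\equiv0$.
\end{corollary}

We do not treat variable leading coefficients when $n\geq2$, nor the real,
time-independent potentials without decay that are also allowed in
\cite{EKPV10}.

To prove Theorem \ref{T1}, we construct solutions of the transposed equation of
the form $e^{-i\zeta x_1+i\zeta^2t}\mu_\zeta(x,t)$. The amplitude is found from
the boundary value problem
\begin{equation}\label{bvp}
\p_t\mu+i\Delta\mu+2\zeta\p_{x_1}\mu=-iV\mu,\qquad
P_-\mu(0)\text{ and }P_+\mu(T)\text{ given},
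\end{equation}
where $P_\pm$ project onto the positive and negative frequencies in $x_1$. For
$\zeta=i\beta$ this is the frequency splitting of \cite{KPV03} and \cite{DMP}.
The point is that the same splitting works for all $\zeta$ in the upper
half-plane, so that $\mu_\zeta$ is a bounded holomorphic function of $\zeta$
once its poles have been removed by a Fredholm determinant. Pairing $u$ with
these solutions gives the Fourier transform of a free wave, and the
Paley--Wiener theorem shows that this correspondence respects tails.

For $n=1$ and regular decaying potentials, holomorphic families of this type
and the associated triangular operators are familiar from the inverse
scattering theory of the KP-I equation \cite{ZS}, \cite{Ma}, \cite{Zho}.
Inverse scattering was also the tool in Zhang's uniqueness theorem for the
cubic equation \cite{Zha}. Uncertainty principles for the Fourier transform on
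half-lines were studied by Nazarov \cite{Na}, and the three that we need are
classical in nature. What is new is the comparison of tails and its
consequences.

\section{Proof of Theorem \ref{T1}}

We write $\langle f,g\rangle=\int_{\rr^n}fg\,dx$, with no complex conjugation,
and denote by $\cH^s$ the Hardy spaces of the half-plane
$\cc_+=\{\im\zeta>0\}$; see \cite{Ko} for the standard facts about them. By the
Paley--Wiener theorem,
\begin{equation}\label{pw}
f\in L^2(\rr)\text{ vanishes on }(r,\infty)
\quad\Longleftrightarrow\quad e^{ir\xi}\hat f\in\cH^2 .
\end{equation}
A function of $\zeta$ with values in a Banach space will be called
\emph{regular} if it is bounded and continuous on $\overline{\cc_+}$ and
holomorphic in $\cc_+$. A family of bounded operators $A_\zeta$ is regular if
$A_\zeta h$ is regular for each $h$. Such a family is uniformly bounded, and it
maps regular functions to regular functions. Regularity is preserved by uniform
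limits.

We treat (a) and (c) together. In case (a), put $F=\phi=0$. In case (c),
translate so that $r_0=0$. Since $u\in C([0,T]:L^2)$ and $[0,T]$ is compact,
there is a bounded set $\Omega\subset\{x_1>0\}$ with
$\inf_t\|u(t)\|_{L^2(\Omega)}>0$, and we put
\[
\phi(t):=\chi_\Omega\,\overline{u(t)}\,/\,\|u(t)\|_{L^2(\Omega)}^2 .
\]
In both cases $F=F\langle u,\phi\rangle$. So $u$ solves a homogeneous linear
equation, whose transpose is
\begin{equation}\label{adj}
\p_t\psi=-i(\Delta\psi+V\psi)-\phi\,\langle F,\psi\rangle .
\end{equation}
The last term is an operator on $L^2(\rr^n)$ whose norm is integrable in $t$.
Hence \eqref{adj}, like \eqref{eq}, is well posed in $X$. For any solution
$\psi$,
\begin{equation}\label{cons}
\frac{d}{dt}\langle u,\psi\rangle
=\langle iVu+F,\psi\rangle
-\big\langle u,\,iV\psi+\phi\langle F,\psi\rangle\big\rangle=0 .
\end{equation}
As usual, the first equality is justified by the Strichartz estimates, after
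approximating the data in $L^2$ and the source terms in $Y$.

\begin{proposition}\label{P}
Let $\psi\in X$ solve \eqref{adj}. There is a regular function $\mu_\zeta$ with
values in $C([0,T]:L^2(\rr^n))$ such that for every $\xi\in\rr$
\[
\psi_\xi:=e^{-i\xi x_1+i\xi^2t}\mu_\xi
\]
belongs to $X$ and solves \eqref{adj}, and $\psi_{\xi_0}=\psi$ for some
$\xi_0\in\rr$.
\end{proposition}

\begin{proof}
The function $\psi_\xi$ solves \eqref{adj} exactly when $\mu=\mu_\xi$ satisfies
\begin{equation}\label{amp}
\p_t\mu+i\Delta\mu+2\zeta\p_{x_1}\mu
=-iV\mu-e^{i\zeta x_1}\phi\,\langle e^{-i\zeta x_1}F,\mu\rangle
\end{equation}
with $\zeta=\xi$. If $\zeta\in\overline{\cc_+}$, then $|e^{i\zeta x_1}|\le1$ on
the support of $\phi$, and $|e^{-i\zeta x_1}|\le1$ on the support of $F$.

First, we factor the right-hand side. Choose $R_0=0$ and $R_j\uparrow\infty$
with $\|F\|_{L^1_tL^2(|x|>R_j)}\le4^{-j}$ for $j\ge1$, and let
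$\sigma(x):=2^{-j}$ for $R_j\le|x|<R_{j+1}$. Then
$\kappa(t):=1+\|F(t)/\sigma\|_2$ is integrable, and
\[
\rho:=(|V|+\kappa\sigma^2)^{1/2}
\]
is positive and satisfies $\rho^2\in\cV$. Since $\Omega$ is bounded,
\[
\|F(t)/\rho\|_2\,\|\phi(t)/\rho\|_2\le\|\phi(t)/\sigma\|_2\le c .
\]
By dominated convergence, the operators
\[
M_\zeta z:=-i\frac{V}{\rho^2}\,z
-\frac{e^{i\zeta x_1}\phi}{\rho}\,
\Big\langle\frac{e^{-i\zeta x_1}F}{\rho},z\Big\rangle
\]
therefore form a regular family on $L^2_{t,x}:=L^2(\rr^n\times[0,T])$. The
right-hand side of \eqref{amp} is $\rho M_\zeta\rho\mu$.

Next, we solve the unperturbed boundary value problem. For $\tau\neq0$ let
$S_\zeta(\tau)$ be the Fourier multiplier on $\rr^n$ with symbol
\begin{equation}\label{symbol}
e^{i\tau|k|^2-2i\zeta\tau k_1}\,\chi_{\{\tau k_1<0\}} .
\end{equation}
This symbol has modulus at most one for $\zeta\in\overline{\cc_+}$. For $0<t<T$,
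and by continuity at the endpoints, define
\begin{equation}\label{EG}
\begin{aligned}
E_\zeta h(t)&:=S_\zeta(t)h+S_\zeta(t-T)h,\\
G_\zeta g(t)&:=\int_0^T\operatorname{sgn}(t-s)\,S_\zeta(t-s)g(s)\,ds .
\end{aligned}
\end{equation}
Then $\mu=E_\zeta h+G_\zeta g$ solves
$\p_t\mu+i\Delta\mu+2\zeta\p_{x_1}\mu=g$, with $P_-\mu(0)=P_-h$ and
$P_+\mu(T)=P_+h$. By Lemma \ref{L1} in the appendix, $E_\zeta:L^2\to X$ and
$G_\zeta:Y\to X$ are bounded uniformly in $\zeta$.

We now have to invert $I-K_\zeta$ on $L^2_{t,x}$, where
$K_\zeta:=M_\zeta\rho G_\zeta\rho$. Using Lemma \ref{L2}, write
$\rho G_\zeta\rho=A_\zeta+B_\zeta$ with $\|M_\zeta A_\zeta\|\le1/2$. Then
\[
I-K_\zeta=(I-M_\zeta A_\zeta)(I-L_\zeta),\qquad
L_\zeta:=(I-M_\zeta A_\zeta)^{-1}M_\zeta B_\zeta .
\]
The Neumann series shows that $(I-M_\zeta A_\zeta)^{-1}$ is a regular family.
Since $B_\zeta$ is regular in the Hilbert--Schmidt norm, so is $L_\zeta$, and
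$\|L_\zeta\|_{HS}\to0$ as $\im\zeta\to\infty$. With the notation of Lemma
\ref{L3}, put
\[
d(\zeta):=D(L_\zeta),\qquad N_\zeta:=N(L_\zeta)(I-M_\zeta A_\zeta)^{-1}.
\]
Both are regular, and
\begin{equation}\label{inv}
(I-K_\zeta)N_\zeta=N_\zeta(I-K_\zeta)=d(\zeta)I .
\end{equation}
Moreover $d(\zeta)\to1$ as $\im\zeta\to\infty$. By the maximum principle there
is $\xi_0\in\rr$ with $d(\xi_0)\neq0$.

For $h\in L^2(\rr^n)$ set
\[
z_\zeta:=N_\zeta M_\zeta\rho E_\zeta h,\qquad
\mu_\zeta:=d(\zeta)E_\zeta h+G_\zeta\rho z_\zeta .
\]
By Lemmas \ref{L1} and \ref{L2}, $\mu_\zeta$ is bounded in $X$ and regular in
$C([0,T]:L^2)$. From \eqref{inv} we get
\[
M_\zeta\rho\mu_\zeta=d(\zeta)M_\zeta\rho E_\zeta h+K_\zeta z_\zeta=z_\zeta,
\]
so $\mu_\zeta$ solves \eqref{amp}.

It remains to choose $h$. Let $\mu:=e^{i\xi_0x_1-i\xi_0^2t}\psi$ and
$z:=M_{\xi_0}\rho\mu$. The function $\mu^0:=\mu-G_{\xi_0}\rho z$ solves
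$\p_t\mu^0+i\Delta\mu^0+2\xi_0\p_{x_1}\mu^0=0$. Hence $\mu^0=E_{\xi_0}h$ with
$h:=P_-\mu^0(0)+P_+\mu^0(T)$. For this $h$ we have
$(I-K_{\xi_0})z=M_{\xi_0}\rho E_{\xi_0}h$, and \eqref{inv} gives
$z_{\xi_0}=d(\xi_0)z$. Therefore $\mu_{\xi_0}=d(\xi_0)\mu$, and we divide the
whole family by the constant $d(\xi_0)$.
\end{proof}

\begin{proof}[Proof of {\rm(a)} and {\rm(c)}]
In both cases $u(0)\neq0$. Apply Proposition \ref{P} to the solution of
\eqref{adj} with $\psi(0)=\overline{u(0)}$, and let
$C_0:=\sup_{\zeta,t}\|\mu_\zeta(t)\|_2$. By \eqref{cons}, the function
\[
\gamma(\xi):=\langle u(t),\psi_\xi(t)\rangle,\qquad\xi\in\rr,
\]
does not depend on $t$. It is bounded and continuous, and
$\gamma(\xi_0)=\|u(0)\|_2^2\ne0$. Thus the free wave $v$ with
$\hat v(\xi,0)=\gamma(\xi)/(\xi+i)$ is nonzero, and for every $t\in[0,T]$
\begin{equation}\label{transform}
\hat v(\xi,t)=\frac{e^{-it\xi^2}\gamma(\xi)}{\xi+i}
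=\frac1{\xi+i}\int_{\rr^n}e^{-i\xi x_1}\mu_\xi(x,t)\,u(x,t)\,dx .
\end{equation}
Fix $r$ and $t$, and write $v(t)=v_1+v_2$, where $v_1$ and $v_2$ come from the
regions $x_1\le r$ and $x_1>r$ in \eqref{transform}. The function
$e^{ir\xi}\hat v_1(\xi)$ is the boundary value of
\[
\frac1{\zeta+i}\int_{x_1\le r}e^{i\zeta(r-x_1)}\mu_\zeta(x,t)\,u(x,t)\,dx,
\]
which is holomorphic in $\cc_+$ and bounded by $C_0\|u(t)\|_2/|\zeta+i|$. It
belongs to $\cH^2$, so $v_1$ vanishes on $(r,\infty)$ by \eqref{pw}. On the
other hand, $|\hat v_2(\xi)|\le C_0\,m_u(r,t)/|\xi+i|$. Consequently
\[
m_v(r,t)\le\|v_2\|_2\le\sqrt\pi\,C_0\,m_u(r,t),
\]
and a multiple of $v$ has the required property.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
We use Proposition \ref{P} with $F=\phi=0$, with the potential
$\overline{V(-x,t)}$, and with any nonzero solution $\psi$. The function
\[
\nu_\zeta(x,t):=\overline{\mu_{-\bar\zeta}(-x,t)}
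\]
is regular, $e^{i\xi x_1-i\xi^2t}\nu_\xi$ solves \eqref{eq} for every real
$\xi$, and $\nu_{-\xi_0}(t)\neq0$ for every $t$. Again let
$C_0:=\sup_{\zeta,t}\|\nu_\zeta(t)\|_2$. For $s\ge0$ define
\[
u_s(x,t):=\int_\rr\frac{e^{is\xi}\,\hat v(\xi,0)}{\xi+i}\,
e^{i\xi x_1-i\xi^2t}\nu_\xi(x,t)\,d\xi .
\]
Since $\hat v(\xi,0)/(\xi+i)$ is integrable and the solution map of \eqref{eq}
is bounded from $L^2$ to $X$, each $u_s$ is a solution.

Let $g\in L^2(\rr^n)$ be supported in $\{x_1\geq r\}$. Then
\[
Q_t(\zeta):=\frac{\langle g,e^{i\zeta(x_1-r)}\nu_\zeta(t)\rangle}{\zeta+i}
\]
belongs to $\cH^2$, with norm at most $\sqrt\pi\,C_0\|g\|_2$, and
\begin{equation}\label{dual}
\langle g,u_s(t)\rangle
=\int_\rr e^{is\xi}\,e^{ir\xi}\,\hat v(\xi,t)\,Q_t(\xi)\,d\xi .
\end{equation}
By \eqref{pw}, the part of $v(t)$ supported in $(-\infty,r]$ contributes the
integral of a function in $\cH^1$, which is zero. The Cauchy--Schwarz
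inequality for the other part gives
\[
m_{u_s}(r,t)\le\sqrt\pi\,C_0\,m_v(r,t).
\]

Finally, we show that some $u_s$ is nonzero. Suppose not. Taking $r$
sufficiently negative, we can choose $g$ for each of the times $t=0,T$ so that
$Q_t(-\xi_0)\ne0$. Then $Q_0$ and $Q_T$ are nonzero almost everywhere on $\rr$.
Since \eqref{dual} vanishes for all $s\geq0$, the nonzero integrable functions
\[
J_t(\xi):=e^{ir\xi}e^{-it\xi^2}\hat v(\xi,0)Q_t(\xi),\qquad t=0,T,
\]
belong to $\cH^1$. They satisfy $e^{-iT\zeta^2}J_0Q_T=J_TQ_0$ almost everywhere
on $\rr$, and hence in $\cc_+$ by the Luzin--Privalov uniqueness theorem. It
follows that $e^{-iT\zeta^2}$ is in the Nevanlinna class of $\cc_+$, so that
$\log|e^{-iT\zeta^2}|$ has a positive harmonic majorant. On the ray
$\arg\zeta=\pi/4$ such a majorant is $O(|\zeta|)$ at infinity, whereas
$\log|e^{-iT\zeta^2}|=T|\zeta|^2$. This contradiction completes the proof.
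\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3} and of Corollary \ref{C}}

We begin with Theorem \ref{T3}, part (a) of which will be used for Theorem
\ref{T2}. Increasing weights are controlled by the tails; in particular,
\begin{equation}\label{layer}
\int e^{2\eta x_1}|u(x,t)|^2dx=2\eta\int_\rr e^{2\eta r}m_u(r,t)^2dr,
\qquad\eta>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that $u\not\equiv0$. By Theorem \ref{T1}(a) and \eqref{layer}, some
nonzero free wave $v$ satisfies the same condition (a), (b) or (c). Let $f$ be
as in \eqref{fourier}, and put
\[
\Phi(\zeta):=\int_0^1\hat f(\zeta+y)\,dy
=\frac1{\sqrt{2\pi}}\int_\rr\frac{1-e^{-ix}}{ix}\,f(x)\,e^{-i\zeta x}dx .
\]
This function is not identically zero, and
\begin{equation}\label{Phi}
|\Phi(\xi)|\le m_v(2T\xi,T),\qquad
|\Phi(\xi+i\eta)|\le\|e^{\eta x}v(0)\|_2 .
\end{equation}
It is holomorphic and continuous up to the boundary in $\cc_+$ in cases (a) and
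(c), and in the strip $0<\im\zeta<\beta$ in case (b). Recall that for a nonzero
bounded holomorphic function on a half-plane or a strip, the logarithm of the
boundary modulus is integrable with respect to harmonic measure. On $\rr$ this
measure has density comparable to $(1+\xi^2)^{-1}$ for $\cc_+$, and to
$e^{-\pi|\xi|/\beta}$ for the strip.

In case (a), $e^{ir_0\zeta}\Phi$ is bounded in $\cc_+$. In case (b), $\Phi$ is
bounded in the strip. In both cases the first inequality in \eqref{Phi}
contradicts the integrability just recalled.

In case (c), let $b:=4BT^2$ and choose $b'$ with $1/(4A)<b'<b$. By
\eqref{layer} and \eqref{Phi}, the function
$\Psi(\zeta):=e^{b\zeta^2}\Phi(\zeta)$ is bounded on $[0,\infty)$, and
\[
|\Psi(Re^{i\theta})|\le c\exp\big(R^2(b\cos2\theta+b'\sin^2\theta)\big).
\]
The coefficient of $R^2$ is negative on an interval $[\theta_0,\pi/2]$ with
$\theta_0<\pi/2$. The Phragm\'en--Lindel\"of principle in the sector
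$0\le\theta\le\theta_0$ then shows that $\Psi$ is bounded in the first
quadrant. So $\Psi(\sqrt z)$ is bounded in $\cc_+$ and decays exponentially
along the negative axis, which is again a contradiction.

To prove sharpness in (a) and (b), let $\Theta$ be the outer function on the
half-plane, respectively the strip, whose boundary modulus is $\omega(2T\xi)$
for real $\xi\ge1/(2T)$ and is $1$ elsewhere. It exists by the hypothesis on
$\omega$, and it is bounded. Define $f$ by
$\hat f=\pi^{-1/2}\Theta/(\xi+i)$. By the Paley--Wiener theorems, $f$ vanishes
on $(0,\infty)$ in the first case, and $e^{\beta x}f\in L^2$ in the second. The
free wave given by \eqref{fourier} has $m_v(r,T)\le\omega(r)$ for $r\ge1$, and
we apply Theorem \ref{T1}(b). For (c) we do the same with $f=e^{-Ax^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{fourier}, statement (i) says that there is a nonzero free wave with
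\begin{equation}\label{vO}
m_v(r,t)=O(\omega_t(r)),\qquad t=0,T .
\end{equation}
So (i), (ii) and (iii) are equivalent by Theorem \ref{T1}, and clearly (iv)
implies (iii). We have to deduce (iv) from \eqref{vO}.

First, we arrange that $m_v(1,t)>0$ for every $t\in[0,T]$. Suppose that
$m_v(1,t_*)=0$. For $t\neq t_*$, Theorem \ref{T3}(a) and time reversal give
$\int_1^\infty r^{-2}\log m_v(r,t)\,dr>-\infty$. Since $m_v$ is monotone in
$r$, it follows that $m_v(r,t)>0$ for all $r$, and that $\log m_v(r,t)=o(r)$.
If $0<t_*<T$, then $\omega_0$ and $\omega_T$ are both at least $e^{-o(r)}$, and
we replace $v$ by a Gaussian wave. If $t_*$ is an endpoint, we apply a Galilean
transformation that moves $|v(t_*)|$ far enough to the right and leaves $|v|$
unchanged at the other endpoint. This preserves \eqref{vO}.

Next, we make the wave smooth and nonvanishing at $x=1$. If
$\vartheta\in C_0^\infty((-\infty,0))$, then $w=\vartheta*v$ is a smooth free
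wave with $m_w\le\|\vartheta\|_1m_v$. For each $t$ some such $\vartheta$ gives
$w(1,t)\ne0$. By compactness there are finitely many such waves
$w_1,\dots,w_k$ with no common zero on $\{1\}\times[0,T]$. The set
\[
\Big\{(\lambda,t)\in\cc^k\times[0,T]:\ \sum_j\lambda_jw_j(1,t)=0\Big\}
\]
is a smooth manifold with boundary, of real dimension $2k-1$, so its projection
to $\cc^k$ has measure zero. Hence some combination $w=\sum\lambda_jw_j$ has no
zeros in $[1-2\delta,1+2\delta]\times[0,T]$, for a small $\delta<1/4$.

For $r=|x|\geq1$ we set $u=r^{(1-n)/2}w(r,t)$. This solves \eqref{eq} with
$V=(n-1)(n-3)/(4r^2)$, and it has the required decay. To extend it to the unit
ball we use the Madelung representation $u=\sqrt\varrho\,e^{iS}$. Let
$0\le\chi\le1$ be smooth, with $\chi(r)=0$ for $r\le1-2\delta$ and $\chi(r)=1$
for $r\ge1-\delta$. Let $\chi_0\in C_0^\infty((1/4,1/2))$ be nonnegative and
nonzero. Put
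\[
\varrho(r,t):=\chi\,r^{1-n}|w|^2+(1-\chi)+\ell(t)\chi_0,
\]
where the smooth function $\ell>0$ is chosen so that
$\int_0^\infty\varrho\,r^{n-1}dr$ equals a large constant, independent of $t$.
For $r<1+\delta$ we have $\varrho>0$, and we define $S$ there by
\begin{equation}\label{phase}
\p_rS=-\frac1{2r^{n-1}\varrho}\int_0^r\p_t\varrho(s,t)\,s^{n-1}ds,\qquad
S(1,t)=\arg w(1,t),
\end{equation}
using a smooth branch of the argument. Near $r=0$, both $\varrho$ and $S$ are
independent of $r$. For $|r-1|<\delta$, the choice of $\ell$ shows that the
integral in \eqref{phase} equals
\[
-\int_r^\infty\p_t|w|^2ds=-2\im(\bar w\,\p_rw)(r,t).
\]
Thus $S=\arg w$ there, and $\sqrt\varrho\,e^{iS}$ is a smooth extension of $u$
with no zeros in the closed unit ball. In that ball we define
$V:=-(i\p_tu+\Delta u)/u$. By \eqref{phase} we have
$\p_t\varrho+2\operatorname{div}(\varrho\nabla S)=0$, and therefore
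\[
V=\p_tS+|\nabla S|^2-\frac{\Delta\sqrt\varrho}{\sqrt\varrho}
\]
is real. Finally, $u\in C([0,T]:H^s)$ for all $s$, so $u\in X$.
\end{proof}

For the endpoint example announced in the introduction, let $16ABT^2=1$, and
let $v$ correspond to $f=e^{-Ax^2}$ in \eqref{fourier}. The nonzero free wave
$\int_0^1v(x+y,t)\,dy$ is $O(x^{-1}e^{-Ax^2})$ at $t=0$ and
$O(x^{-1}e^{-Bx^2})$ at $t=T$, as $x\to+\infty$. Taking its tails for
$\omega_0$ and $\omega_T$, we obtain from (iv) a real potential and a nonzero
solution satisfying \eqref{hardy}.

\begin{proof}[Proof of Corollary \ref{C}]
Suppose that $u\not\equiv0$. By the energy inequality, $u(t)\ne0$ for every
$t$. For each $t$, the Liouville change of variable
\[
y(x,t):=x-\int_x^\infty(a(x',t)^{-1/2}-1)\,dx'
\]
is a diffeomorphism of $\rr$, and $y-x\to0$ as $x\to+\infty$, uniformly in $t$.
We regard $b:=\p_ty$, $a$, $W$ and $u$ as functions of $(y,t)$, and set
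\[
\theta(y,t):=-\frac12\int_y^\infty b(y',t)\,dy',\qquad w:=e^{i\theta}a^{1/4}u .
\]
Then $|w|^2dy=|u|^2dx$, and a computation gives
\[
\p_tw=i(\p_y^2w+Vw),\qquad
V=W+\p_t\theta+\frac{b^2}4-a^{-1/4}\p_y^2(a^{1/4}).
\]
Here $b$ and $\p_tb$ are $O(y^{-1-\epsilon})$. So $V-W$ is locally bounded and
tends to zero as $y\to+\infty$, uniformly in $t$.

Choose $r_0$ with $m_w(r_0,t)>0$ for all $t$, and a smooth $0\le\chi\le1$ that
vanishes for $y\le r_0-1$ and equals one for $y\ge r_0$. Theorem \ref{T1}(c)
applies to $\chi w$, with $p=1$, with the potential $V$ restricted to
$y>r_0-1$, and with $F=-i(2\chi'\p_yw+\chi''w)$. It gives a nonzero free wave
with $m_v(r,t)\le m_u(r-1,t)$ for all large $r$. Conditions (a)--(c) are stable
under this shift, after decreasing $A$ and $B$ slightly, so $v$ contradicts
Theorem \ref{T3}.
\end{proof}

\section{Appendix}

The estimates in the first lemma are a form of the $L^p$ Carleman inequalities
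of Ionescu and Kenig \cite{IK}. With $\zeta$ complex, they follow from the
maximum principle.

\begin{lemma}\label{L1}
The operators in \eqref{EG} satisfy
\[
\|E_\zeta h\|_X\le c\|h\|_2,\qquad\|G_\zeta g\|_X\le c\|g\|_Y,
\]
with $c$ independent of $\zeta\in\overline{\cc_+}$. For $h\in L^2$ and
$g\in Y$, the functions $E_\zeta h$ and $G_\zeta g$ are regular with values in
$C([0,T]:L^2)$.
\end{lemma}

\begin{proof}
The symbol \eqref{symbol} is holomorphic in $\zeta$ and bounded by one. For
$|\tau|\le T$, its values at $\zeta,\zeta'\in\overline{\cc_+}$ differ by at
most $\min(2,2T|k_1||\zeta-\zeta'|)$. By dominated convergence, $E_\zeta h$ and
$G_\zeta g$ are regular in $C([0,T]:L^2)$ when $h\in L^2$ and
$g\in L^1_tL^2_x$.

For real $\xi$, the unitary group
$U_\xi(t):=e^{-it\Delta-2\xi t\p_{x_1}}$ differs from $e^{-it\Delta}$ by a
translation in $x$. It therefore obeys the homogeneous and inhomogeneous
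Strichartz estimates \cite{KT} with constants independent of $\xi$. Since
\begin{align*}
E_\xi h(t)&=U_\xi(t)\big(P_-h+U_\xi(-T)P_+h\big),\\
G_\xi g(t)&=\int_0^tU_\xi(t-s)g(s)\,ds
-U_\xi(t)P_+\int_0^TU_\xi(-s)g(s)\,ds,
\end{align*}
the desired bounds hold on the real axis.

Now let $g,g_1\in L^1_tL^2_x$. The scalar function
$\int_0^T\langle g_1,G_\zeta g\rangle\,dt$ is regular, and on $\rr$ it is
bounded by $c\|g_1\|_Y\|g\|_Y$. By the maximum principle the same bound holds
in $\cc_+$. Duality gives the estimate for $G_\zeta$, and the same argument
applies to $E_\zeta$. As $L^1_tL^2_x$ is dense in $Y$, both the estimate and
the regularity extend to all $g\in Y$.
\end{proof}

\begin{lemma}\label{L2}
Let $\rho\geq0$ with $\rho^2\in\cV$. Then multiplication by $\rho$ is bounded
from $X$ to $L^2_{t,x}$ and from $L^2_{t,x}$ to $Y$, and the families
$\rho E_\zeta:L^2\to L^2_{t,x}$ and $\rho G_\zeta\rho:L^2_{t,x}\to L^2_{t,x}$
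are regular. For every $\epsilon>0$ one can write
\[
\rho G_\zeta\rho=A_\zeta+B_\zeta,\qquad\|A_\zeta\|\le\epsilon,\qquad
\|B_\zeta\|_{HS}\le\frac{c_\epsilon}{1+\im\zeta},
\]
where $A_\zeta$ is a regular family and $B_\zeta$ is regular in the
Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
By H\"older's inequality, for any measurable $\rho_1$,
\begin{equation}\label{holder}
\|\rho_1w\|_{L^2_{t,x}}\le c\|\rho_1^2\|_Z^{1/2}\|w\|_X,\qquad
\|\rho_1z\|_Y\le c\|\rho_1^2\|_Z^{1/2}\|z\|_{L^2_{t,x}} .
\end{equation}
Since $(\rho-\rho_0)^2\le|\rho^2-\rho_0^2|$ for $\rho_0\ge0$, we can make
$\|(\rho-\rho_0)^2\|_Z$ as small as we wish with $\rho_0$ bounded and compactly
supported. By \eqref{holder} and Lemma \ref{L1}, the regular families
$\rho_0E_\zeta$ and $\rho_0G_\zeta\rho_0$ then approximate $\rho E_\zeta$ and
$\rho G_\zeta\rho$ in norm, uniformly in $\zeta$. This proves the first
assertion.

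Fix $\rho_0$ with $\|\rho G_\zeta\rho-\rho_0G_\zeta\rho_0\|\le\epsilon/2$. The
part of $\rho_0G_\zeta\rho_0$ coming from $|t-s|\le\delta$ in \eqref{EG} has
norm at most $2\delta\|\rho_0\|_\infty^2$, which is less than $\epsilon/2$ for
small $\delta$. Let $B_\zeta$ be the part coming from $|t-s|>\delta$, and let
$A_\zeta:=\rho G_\zeta\rho-B_\zeta$.

The convolution kernel of $S_\zeta(\tau)$ is a product of two factors. One is
the free kernel in $(x_2,\dots,x_n)$, which has modulus
$(4\pi|\tau|)^{-(n-1)/2}$. The other is the Fresnel integral
\[
\frac1{2\pi}\int_0^\infty e^{i\tau k^2+i\lambda k}\,dk,\qquad
\lambda=2\zeta|\tau|-x_1\operatorname{sgn}\tau .
\]
After an integration by parts, this integral converges locally uniformly in
$\im\lambda\geq0$. So it is continuous there and holomorphic in the interior.
It is bounded by $c|\tau|^{-1/2}$, by van der Corput's lemma, and trivially by
$1/\im\lambda$. Hence the kernel of $B_\zeta$ is regular in $\zeta$ at each
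point, is supported in a fixed compact set, and is bounded by
$c_\epsilon/(1+\im\zeta)$. Dominated convergence completes the proof.
\end{proof}

The last lemma collects the classical properties of the Carleman--Fredholm
determinant $D(L)=\det_2(I-L)$; see \cite[Section XI.6]{DS} and \cite{Si}.

\begin{lemma}\label{L3}
On the space of Hilbert--Schmidt operators on a separable Hilbert space there
are a scalar holomorphic function $D$ and a holomorphic function $N$ with
values in the bounded operators, both bounded on bounded sets, such that
$D(0)=1$ and
\[
(I-L)N(L)=N(L)(I-L)=D(L)\,I .
\]
\end{lemma}

\end{document}
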